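\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Uniqueness problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Coagulation Cascades: The uniqueness problem for Smoluchowski's equation and its critical moment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The discrete Smoluchowski equation has a mass-conserving solution whenever its kernel grows at most linearly and the initial mass is finite. We show that this solution need not be unique, and we find the exact moment that restores uniqueness for measure-valued solutions. For kernels bounded by a multiple of $(1+x)^\alpha(1+y)^\beta$ when $x\le y$, with $0\le\alpha\le\beta\le1$, the critical order is $\beta+\max\{\alpha,\beta/2\}$. The order given by Norris's theorem (1999) is $2\beta$. For kernels of linear growth the critical order is $3/2$, and when $\alpha+\beta\le1$, finite mass guarantees uniqueness if and only if $\beta\le2/3$. The uniqueness proof has parallels with the single-path reduction and the trace condition introduced by Dascaliuc, Pham, Thomann and Waymire for Yule cascades. The counterexamples are explosive cascades.
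\end{abstract}

\section{Background Motivation and Definition of the Problem}

Smoluchowski's equation describes a population of particles in which two particles of sizes $x$ and $y$ merge at rate $K(x,y)$. For integer sizes, the concentrations $c_k(t)$ satisfy
\begin{equation}\label{discrete}
\dot c_k=\frac12\sum_{i+j=k}K(i,j)c_ic_j-c_k\sum_{j\ge1}K(k,j)c_j,\qquad k\ge1.
\end{equation}
See \cite{Aldous,BLL} for surveys. A \emph{kernel} is a symmetric Borel function $K:(0,\infty)^2\to[0,\infty)$. The following formulation covers both \eqref{discrete} and the equation for densities.

\begin{definition}\label{solution}
A \emph{solution} on $[0,T]$ is a measurable family $(\mu_t)$ of finite positive measures on $(0,\infty)$ such that $\int_0^T\iint_{B\times(0,\infty)}K\,d\mu_s\,d\mu_s\,ds<\infty$ for every bounded Borel set $B$, and
\begin{equation}\label{weak}
\int f\,d\mu_t=\int f\,d\mu_0+\frac12\int_0^t\!\iint\big[f(x+y)-f(x)-f(y)\big]K(x,y)\,\mu_s(dx)\mu_s(dy)\,ds
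\end{equation}
for all $t\le T$ and all bounded Borel functions $f$ of bounded support. A \emph{global} solution is a solution on every $[0,T]$.
\end{definition}

Ball and Carr \cite{BC} proved that \eqref{discrete} has a global mass-conserving solution if $K(i,j)\le\kappa(i+j)$ and the initial mass $\sum kc_k(0)$ is finite. For data of finite mass, they obtained uniqueness under the stronger bound $K(i,j)\le\kappa\sqrt{ij}$. Norris \cite{Norris} proved local existence and uniqueness when $K(x,y)\le\varphi(x)\varphi(y)$ for a continuous sublinear $\varphi$ with $\int\varphi^2d\mu_0<\infty$. For kernels of linear growth this requires a second moment. He also gave an example of non-uniqueness, with a rapidly growing kernel. Fournier and Lauren\c cot \cite{FL} lowered the required moment to the degree of homogeneity of $K$, for kernels that satisfy certain bounds on their derivatives. As far as we know, the gap between the existence and uniqueness theories under growth conditions alone has remained open.

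\begin{problem}
\emph{If $K$ grows at most linearly, does an initial state of finite mass determine the solution? If it does not, which moment is needed?}
\end{problem}

Our approach has parallels with the work of Dascaliuc, Pham, Thomann and Waymire \cite{DPTW} on doubly stochastic Yule cascades. There, uniqueness for a quadratic evolution equation is tied to non-explosion of a binary cascade. Non-explosion is proved by reducing the tree to one path, along which the dynamics is Markov, and estimating the resulting operator in $L^2$. The Cauchy--Schwarz inequality turns this estimate into a trace condition.

Our proof has two similar steps. The history of a particle is a binary tree of mergers, and we follow the path through the larger partner at each merger. Along this path the size jumps when a smaller particle is absorbed, and the path ends when it meets a larger one. This Markov process is not reversible, so the space $L^2$ of an invariant measure used in \cite{DPTW} is unavailable. We work with square roots of densities in its place. Tagged particles were used for coagulation in \cite{DFT}, and the comparison of jump processes through Hellinger integrals is classical \cite[Ch.~IV]{JS}.

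\begin{remark}\label{heuristic}
The following heuristic explains the answer. If $K(x,y)\approx y^\beta$, a particle of size $y$ has about $y^\beta$ collisions per unit time. An $L^1$ comparison allows each collision to transmit an error, and leads to the moment of order $2\beta$. But $y^\beta$ random samples can detect only a relative error of order $y^{-\beta/2}$. The particle in turn removes small particles with strength $y^\beta$. The gain around this loop is $\int y^{3\beta/2}\mu(dy)$.
\end{remark}

Section \ref{settings} introduces the class of kernels. Section \ref{main} states the main results and proves uniqueness. The counterexamples are built in Section \ref{cascade}. Sections \ref{examples} and \ref{closing} contain examples and open questions, and the appendix proves the standard moment bounds that we use.

\section{Kernels of Type $(\alpha,\beta)$}\label{settings}

Write $\phi(x)=1+x$ and $M_p(\mu)=\int\phi^p\,d\mu$.

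\begin{definition}
Let $0\le\alpha\le\beta\le1$. A kernel is of \emph{type $(\alpha,\beta)$} if, for some $\kappa>0$,
\[
K(x,y)\le\kappa\,\phi(x)^\alpha\phi(y)^\beta\qquad\text{whenever }x\le y.
\]
The \emph{critical order} of this type is
\[
p_*=\beta+\gamma,\qquad\text{where }\gamma=\max\{\alpha,\beta/2\}.
\]
\end{definition}

No regularity is assumed. Type $(0,1)$ consists of the kernels bounded by a multiple of $1+x+y$. Norris's theorem applies to type $(\alpha,\beta)$ under a moment of order $2\beta$, and $p_*<2\beta$ unless $\alpha=\beta$. We will use one further statement from \cite[Thm.~2.1]{Norris}:
\begin{itemize}
\item[(N)] If $K(x,y)\le\kappa(\phi(x)+\phi(y))$ and $M_2(\mu_0)<\infty$, there is a global solution starting from $\mu_0$.
\end{itemize}

For a weight $w$ and measures $\mu,\nu$ with densities $c,d$ relative to a measure $m$, put
\[
H_w(\mu,\nu)=\int w\,\big(\sqrt c-\sqrt d\,\big)^2\,dm .
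\]
This weighted squared Hellinger distance does not depend on the choice of $m$.

\section{Main Results}\label{main}

The first lemma bounds the growth of $H_w$ by three quantities attached to the path through the larger partner. The first two come from its jumps. The third is a trace, and comes from its killing rate.

\begin{lemma}[Key Lemma]\label{key}
Let $K$ be of type $(\alpha,\beta)$, and let $w:(0,\infty)\to[1,\infty)$ be nondecreasing with $w(2y)\le2w(y)$. Let $\mu,\nu$ be solutions on $[0,T]$, put $\sigma_t=\mu_t+\nu_t$, and assume that $\sup_t\int w\phi^\beta\,d\sigma_t<\infty$. Define
\begin{align*}
C_1(t)&=\sup_x\frac1{w(x)}\int_{y\ge x}K(x,y)\,w(y)\,\sigma_t(dy),\\
C_2(t)&=\sup_y\frac1{w(y)}\int_{x\le y}K(x,y)\big(w(x+y)-w(y)\big)\,\sigma_t(dx),\\
C_3(t)^2&=\iint_{x\le y}K(x,y)^2\,\frac{w(x)}{w(y)}\,\sigma_t(dx)\sigma_t(dy).
\end{align*}
If $C_1+C_2+C_3\le C$ on $[0,T]$, then $H_w(\mu_t,\nu_t)\le e^{3Ct}H_w(\mu_0,\nu_0)$ for $t\le T$.
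\end{lemma}

\begin{proof}
\emph{Step 1: densities.} The hypotheses make $\iint K(x,y)w(x+y)\,d\sigma_t\,d\sigma_t$ bounded in $t$. Hence \eqref{weak} extends to all bounded Borel $f$, and both solutions are Lipschitz in total variation. Let $\pi$ be a probability measure dominating $\sigma_t$ for all rational $t$. By continuity it dominates every $\sigma_t$. Put $m=\sum_{k\ge1}2^{-k}\pi^{*k}$, so that $m*m\ll m$.

For $g\ge0$, let $G[g]$ be the $m$-density of the image of $\frac12K(x,y)g(x)g(y)\,m(dx)m(dy)$ under $(x,y)\mapsto x+y$. Let $\Lambda[g](x)=\int K(x,y)g(y)\,m(dy)$. By \eqref{weak} and Fubini's theorem, $\mu_t$ and $\nu_t$ have jointly measurable densities $c_t$ and $d_t$ which, at $m$-almost every point, are absolutely continuous in $t$ and satisfy
\[
\partial_tc=G[c]-\Lambda[c]\,c,\qquad\partial_td=G[d]-\Lambda[d]\,d .
\]
At each point, $\Lambda[c]$ and $\Lambda[d]$ are bounded in $t$. Set $u=\sqrt c$, $v=\sqrt d$ and $h=u-v$.

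\emph{Step 2: the geometric mean.} For every constant $\xi>0$,
\[
\xi\,c(x)c(y)+\xi^{-1}d(x)d(y)\ge2\,(uv)(x)\,(uv)(y).
\]
Therefore $\xi G[c]+\xi^{-1}G[d]\ge2G[uv]$ outside a null set. Using rational $\xi$ and continuity, we may take the same null set for all $\xi$. For $\varepsilon>0$ let $\eta=\sqrt{(c+\varepsilon)(d+\varepsilon)}$, and choose $\xi=\sqrt{(d+\varepsilon)/(c+\varepsilon)}$ at each point. Since $\xi c\le\eta$ and $\xi^{-1}d\le\eta$,
\[
2\,\partial_t\eta=\xi\,\partial_tc+\xi^{-1}\partial_td\ge2G[uv]-\big(\Lambda[c]+\Lambda[d]\big)\eta .
\]
Integrate in time and let $\varepsilon\to0$. As $h^2=c+d-2uv$, this gives
\begin{equation}\label{pointwise}
h_t^2\le h_0^2+\int_0^t\Big(G[c]+G[d]-2G[uv]-h\,\big(u\Lambda[c]-v\Lambda[d]\big)\Big)\,ds .
\end{equation}

\emph{Step 3: reduction to one path.} Let $K^<(x,y)$ equal $K(x,y)$, $\frac12K(x,y)$ or $0$ according as $x<y$, $x=y$ or $x>y$. Put
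\[
\Pi(x,y)=u(x)u(y)-v(x)v(y),\qquad
\Theta(x,y)=w(x)h(x)\big[u(x)c(y)-v(x)d(y)\big].
\]
Write $H(t)=H_w(\mu_t,\nu_t)$ and integrate \eqref{pointwise} against $w\,dm$. Every term is integrable, by the bound at the start of Step 1. We obtain $H(t)\le H(0)+\int_0^tI\,ds$, where
\[
I=\iint K^<(x,y)\Big\{w(x+y)\,\Pi(x,y)^2-\Theta(y,x)-\Theta(x,y)\Big\}\,m(dx)m(dy).
\]
We pair the creation of the merged particle with the loss of the larger partner $y$. Expanding both sides verifies the identity
\begin{equation}\label{identity}
w(y)\,\Pi(x,y)^2-\Theta(y,x)=w(y)\,u(y)v(y)\,h(x)^2 .
\end{equation}
For the smaller partner, $u(x)c(y)-v(x)d(y)=h(x)c(y)+v(x)(u+v)(y)h(y)$. Hence
\[
-\Theta(x,y)\le w(x)\,v(x)\,|h(x)|\,(u+v)(y)\,|h(y)| .
\]
It follows that $I\le I_1+I_2+I_3$, where
\begin{align*}
I_1&=\iint K^<(x,y)\,w(y)\,u(y)v(y)\,h(x)^2\,dm\,dm,\\
I_2&=\iint K^<(x,y)\,\big(w(x+y)-w(y)\big)\,\Pi(x,y)^2\,dm\,dm,\\
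I_3&=\iint K^<(x,y)\,w(x)\,v(x)\,|h(x)|\,(u+v)(y)\,|h(y)|\,dm\,dm .
\end{align*}

\emph{Step 4: the $L^2$ bounds.} Since $uv\le\frac12(c+d)$, we have $I_1\le\frac12C_1H$. Next, $\Pi=u(x)h(y)+v(y)h(x)$, so
\[
\Pi^2\le2c(x)h(y)^2+2d(y)h(x)^2 .
\]
Also $0\le w(x+y)-w(y)\le w(y)$ for $x\le y$. Thus $I_2\le2C_2H+2C_1H$.

Finally, $I_3$ is the quadratic form of the integral kernel
\[
k(x,y)=K^<(x,y)\sqrt{w(x)/w(y)}\;v(x)\,(u+v)(y),
\]
evaluated at the function $\sqrt w\,|h|$, whose squared norm in $L^2(m)$ is $H$. Since $\iint k^2\,dm\,dm\le2C_3^2$, the Cauchy--Schwarz inequality gives $I_3\le\sqrt2\,C_3H$.

Altogether $I\le3CH$. As $H$ is bounded, Gronwall's lemma completes the proof.
\end{proof}

\begin{remark}
The bound on $I_3$ is the counterpart of the trace estimate in \cite{DPTW}. The square-root gain described in Remark \ref{heuristic} comes from \eqref{identity}: the large collision rate of $y$ multiplies $h(x)^2$ and not $|h(x)|$.
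\end{remark}

The next two theorems show that $p_*$ is the exact threshold.

\begin{thm}\label{unique}
Let $K$ be of type $(\alpha,\beta)$, and let $w=\phi^\gamma$.
\begin{itemize}
\item[(a)] If two solutions satisfy $M_{p_*}(\mu_t+\nu_t)\le M$ on $[0,T]$, then
\[
H_w(\mu_t,\nu_t)\le e^{9\kappa Mt}H_w(\mu_0,\nu_0),\qquad t\le T .
\]
\item[(b)] If $\mu$ is a solution with $\sup_{t\le T}M_{p_*}(\mu_t)<\infty$, then it is the only solution on $[0,T]$ starting from $\mu_0$. If $M_{p_*}(\mu_0)<\infty$, every solution has this property for some $T>0$.
\end{itemize}
\end{thm}

\begin{thm}\label{sharp}
Let $0\le\alpha\le\beta\le1$ and $0<p<p_*$. There are a kernel of type $(\alpha,\beta)$, a measure $\mu_0$ on $[1,\infty)$ with $M_p(\mu_0)<\infty$, and two global solutions starting from $\mu_0$ that differ at every time $t\in(0,1]$. If
\[
p<\alpha+\beta\qquad\text{or}\qquad(p+2)(p-\beta)<\beta,
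\]
they can be taken to be solutions of the discrete equation \eqref{discrete}.
\end{thm}

Theorem \ref{sharp} is proved in Section \ref{cascade}.

\begin{proof}[Proof of Theorem \ref{unique}]
(a) We apply Lemma \ref{key}. Let $x\le y$. Then $K(x,y)\le\kappa\phi(x)^\gamma\phi(y)^\beta$, which gives $C_1\le\kappa M$.

Concavity gives $w(x+y)-w(y)\le w(y)\phi(x)/\phi(y)$. Since $\beta\le1$,
\[
K(x,y)\frac{\phi(x)}{\phi(y)}\le\kappa\,\phi(x)^{1+\gamma}\phi(y)^{\beta-1}\le\kappa\,\phi(x)^{p_*},
\]
and so $C_2\le\kappa M$.

For the trace,
\[
K(x,y)^2\frac{w(x)}{w(y)}\le\kappa^2\phi(x)^{3\gamma}\phi(y)^{2\beta-\gamma}
=\kappa^2\phi(x)^{p_*}\phi(y)^{p_*}\Big(\frac{\phi(x)}{\phi(y)}\Big)^{2\gamma-\beta}.
\]
The last factor is at most one because $\gamma\ge\beta/2$. Hence $C_3\le\kappa M$, and we may take $C=3\kappa M$.

(b) Choose $M>0$ with $M_{p_*}(\mu_t)\le M$ on $[0,T]$, and let $\nu$ be any solution with $\nu_0=\mu_0$. Suppose that $\nu_s=\mu_s$. By Lemma \ref{moments}(a,b), $M_{p_*}(\nu_t)\le2M$ for $s\le t\le s+1/(8\kappa M)$, $t\le T$. By part (a), $\nu_t=\mu_t$ for these $t$. Finitely many such steps cover $[0,T]$. The last assertion is also contained in Lemma \ref{moments}(a,b).
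\end{proof}

\begin{cor}\label{global}
Let $\alpha+\beta\le1$ and $p=\max\{1,3\beta/2\}$. If $K$ is of type $(\alpha,\beta)$ and $M_p(\mu_0)<\infty$, there is exactly one global solution starting from $\mu_0$, and it conserves mass. The condition $M_1(\mu_0)<\infty$ guarantees uniqueness for all kernels of type $(\alpha,\beta)$ if and only if $\beta\le2/3$.
\end{cor}

\begin{proof}
Here $p_*\le p$. By Lemma \ref{moments}(a,c), every solution conserves mass and has $M_p(\mu_t)$ bounded on bounded time intervals. Uniqueness follows from Theorem \ref{unique}(b).

For existence, let $\mu^k$ be the solution given by (N) for the restriction of $\mu_0$ to $(0,k]$. The bounds on $M_p(\mu_t^k)$ are uniform in $k$. For $j>k$ we have $H_w(\mu_0^j,\mu_0^k)\le\int_{x>k}w\,d\mu_0$, which tends to zero. Moreover, for any two measures,
\[
\int\phi^\beta\,d|\mu-\nu|\le\big(2H_w(\mu,\nu)\,M_{2\beta-\gamma}(\mu+\nu)\big)^{1/2},
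\]
and $2\beta-\gamma\le p_*$. By Theorem \ref{unique}(a), $\mu_t^k$ converges in the norm on the left, locally uniformly in $t$. Since $K(x,y)\le\kappa\phi(x)^\beta\phi(y)^\beta$, the limit satisfies \eqref{weak}.

If $\beta\le2/3$, then $p=1$. If $\beta>2/3$, then $p_*>1$, and Theorem \ref{sharp} gives a counterexample with $M_1(\mu_0)<\infty$.
\end{proof}

\section{An Explosive Cascade Below the Critical Order}\label{cascade}

We build infinitely many generations of particles. Generation $n$ detects a small imbalance between two species and creates a larger imbalance in generation $n-1$. The times taken by these steps are summable, so a sign chosen at infinity reaches the first generation in finite time.

Two devices are taken from Norris's example \cite{Norris}: rationally independent sizes, and an infinite chain of species truncated in two different ways. The detection rule is Wald's sequential test \cite{Wald}.

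Fix an integer $\Gamma\ge2$ and a summable sequence $s_n\in(0,1]$. For $n\ge1$ put
\begin{equation}\label{parameters}
\begin{gathered}
\tau_n=1000^{-n},\qquad\epsilon_n=\Gamma^{-n},\qquad\lambda_n=\frac{\epsilon_{n+1}\tau_{n+1}}{10},\qquad L_n=\frac4{\lambda_n},\\
r_n=\frac1{8\lambda_n^2\tau_{n+1}},\qquad R_n=\frac{r_n}{s_n},\qquad\rho_n=\frac{\epsilon_n}{R_n}.
\end{gathered}
\end{equation}
Note that $L_n$ is an integer.

Generation $n$ has two \emph{signal} species, of sizes $a_n^\pm$, and two \emph{marker} species, of sizes $b_n^\pm$. Each has initial concentration $s_n$. It also has \emph{probes}, with initial size $y_n$ and concentration $\rho_n$. The \emph{state} of a probe is either a score $j\in\{-L_n,\dots,L_n\}$, initially $0$, or one of the two active states $\oplus$ and $\ominus$. A probe of generation $n$ takes part in the following mergers, each with rate constant $R_n$.
\begin{itemize}
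\item[(R1)] With score $|j|<L_n$, it absorbs $a_n^\pm$, and its score becomes $j\pm1$.
\item[(R2)] With score $L_n$, it absorbs $b_n^+$ and enters $\oplus$. With score $-L_n$, it absorbs $b_n^-$ and enters $\ominus$.
\item[(R3)] If $n\ge2$, it absorbs $a_{n-1}^-$ while in $\oplus$ and $a_{n-1}^+$ while in $\ominus$. Its state does not change.
\end{itemize}
A kernel depends only on sizes, so we require the following.
\begin{itemize}
\item[(C)] The numbers $a_n^\pm,b_n^\pm$ are all distinct, and none is a size that a probe can reach. The size of a probe determines its generation and its state.
\end{itemize}
Under (C), define $K(x,y)=K(y,x)=R_n$ if $y$ is a size reachable by a probe of generation $n$ and the rules let that probe absorb $x$. Put $K=0$ on all other pairs.

\begin{prop}\label{two}
Under \textup{(C)}, there are two global solutions starting from
\[
\mu_0=\sum_{n\ge1}\Big(s_n\big(\delta_{a_n^+}+\delta_{a_n^-}+\delta_{b_n^+}+\delta_{b_n^-}\big)+\rho_n\delta_{y_n}\Big)
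\]
that differ at every $t\in(0,1]$.
\end{prop}

\begin{proof}
\emph{Step 1: a reduced system.} Let $A_n^\pm$ and $B_n^\pm$ be the concentrations of signals and markers. Let $q_{n,j}$ be the total concentration of probes with score $j$, and $P_n^+$, $P_n^-$ those of probes in $\oplus$, $\ominus$. The rules give
\begin{equation}\label{reduced}
\dot A_n^\pm=-\Big(R_n\sum_{|j|<L_n}q_{n,j}+R_{n+1}P_{n+1}^\mp\Big)A_n^\pm,
\qquad
\dot B_n^\pm=-R_n\,q_{n,\pm L_n}B_n^\pm .
\end{equation}
We complete \eqref{reduced} by the forward equations of a finite Markov chain, whose law is $(q_{n,j},P_n^\pm)/\rho_n$. This chain starts at $0$. It jumps from $j$ to $j\pm1$ at rate $R_nA_n^\pm(t)$ when $|j|<L_n$, and from $\pm L_n$ to the corresponding active state at rate $R_nB_n^\pm(t)$.

First keep only the generations $n\le N$, and set $P_{N+1}^+\equiv\rho_{N+1}$ and $P_{N+1}^-\equiv0$. This is a finite polynomial system. It preserves nonnegativity and the total concentration $\rho_n$ of probes, and $A_n^\pm,B_n^\pm$ are nonincreasing. So it has a global solution. Since $R_n\rho_n+R_{n+1}\rho_{n+1}=\epsilon_n+\epsilon_{n+1}\le1$,
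\begin{equation}\label{rates}
r_n/3\le R_nA_n^\pm(t),\ R_nB_n^\pm(t)\le r_n\qquad\text{for }0\le t\le1 .
\end{equation}

\emph{Step 2: passing the sign down.} We prove by downward induction that
\begin{equation}\label{induction}
P_n^-\le\rho_n/10\ \text{ on }[0,1],\qquad P_n^+\ge\rho_n/2\ \text{ on }[\tau_n,1].
\end{equation}
This holds for $n=N+1$. Assume it for $n+1$, and let $z_n=\log(A_n^+/A_n^-)$. By \eqref{reduced},
\[
z_n(0)=0,\qquad\dot z_n=R_{n+1}\big(P_{n+1}^+-P_{n+1}^-\big).
\]
So $\dot z_n\ge-\epsilon_{n+1}/10$ on $[0,\tau_{n+1}]$ and $\dot z_n\ge4\epsilon_{n+1}/10$ on $[\tau_{n+1},1]$. Consequently
\begin{equation}\label{bias}
z_n\ge-\lambda_n\ \text{ on }[0,1],\qquad z_n\ge3\lambda_n\ \text{ on }[2\tau_{n+1},1].
\end{equation}

Write $\lambda=\lambda_n$. Let $D_t$ be the score of the chain, frozen at the time $\vartheta$ when it first reaches $\pm L_n$. For $|j|<L_n$, the generator multiplies the function $e^{-\lambda j}$ by
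\[
g(t)=R_nA_n^-(t)\,\big(e^\lambda-1\big)\big(1-e^{z_n(t)-\lambda}\big).
\]
Hence $Z_t=\exp\big(-\lambda D_t-\int_0^{t\wedge\vartheta}g\big)$ is a martingale of mean one. By \eqref{rates}, \eqref{bias} and the inequalities $\lambda\le e^\lambda-1\le2\lambda$,
\[
g\le4r_n\lambda^2=\frac1{2\tau_{n+1}}\ \text{ on }[0,2\tau_{n+1}],\qquad
g\le-\frac23r_n\lambda^2=-\frac1{12\tau_{n+1}}\ \text{ on }[2\tau_{n+1},1].
\]
Thus $\int_0^tg\le1$ for all $t\le1$, and $\int_0^{\tau_n/2}g\le1-498/12<-40$.

Recall that $\lambda L_n=4$. On the event $D_1=-L_n$ we have $Z_1\ge e^3$. On the event $\vartheta>\tau_n/2$ we have $Z_{\tau_n/2}\ge e^{36}$. Markov's inequality gives
\[
\mathbb P(D_1=-L_n)\le e^{-3}<\tfrac1{20},\qquad\mathbb P(\vartheta>\tau_n/2)\le e^{-36}.
\]
By \eqref{rates}, a chain that has reached $L_n$ by time $\tau_n/2$ fails to be active at time $\tau_n$ with probability at most $e^{-r_n\tau_n/6}\le e^{-20}$. Therefore $P_n^-\le\rho_n/20$ on $[0,1]$, and
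\[
P_n^+(\tau_n)\ge\big(1-\tfrac1{20}-e^{-36}-e^{-20}\big)\rho_n .
\]
Since $P_n^+$ is nondecreasing, \eqref{induction} follows.

\emph{Step 3: removing the truncation.} Each unknown and its derivative are bounded uniformly in $N$, and each equation involves finitely many unknowns. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges locally uniformly on $[0,\infty)$. The limit solves the full reduced system and satisfies \eqref{bias} for every $n$.

The full system and its initial data are invariant under exchanging $+$ with $-$ and $j$ with $-j$. This gives a second solution, in which $z_n$ has the opposite sign. For $t\in(0,1]$, choose $n$ with $2\tau_{n+1}\le t$. Then $A_n^+(t)>A_n^-(t)$ for the first solution, and the reverse holds for the second.

\emph{Step 4: recovering the sizes.} Take either solution. Let $Y_n(t)$ be the Markov jump process, started at $y_n$, which performs each merger allowed by (R1)--(R3) at rate $R_n$ times the current concentration of the absorbed species. Its total jump rate is at most $2R_n$, so it is defined for all times. Set
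\[
\mu_t=\sum_{n\ge1}\Big(\sum_\pm\big(A_n^\pm(t)\,\delta_{a_n^\pm}+B_n^\pm(t)\,\delta_{b_n^\pm}\big)+\rho_n\,\mathrm{Law}\big(Y_n(t)\big)\Big).
\]
By (C), the state of $Y_n$ is well defined, and it evolves as the chain of Step 1. The total concentrations of probes in the various states are therefore $q_{n,j}$ and $P_n^\pm$. Hence \eqref{reduced} is the coagulation equation at the sizes $a_n^\pm,b_n^\pm$, and the forward equation of $Y_n$ is the coagulation equation at the probe sizes. The total merger rate is at most $\sum_n2R_n\rho_n=2\sum_n\epsilon_n<\infty$. We may thus sum over the atoms to obtain \eqref{weak}.
\end{proof}

It remains to choose the sizes.

\begin{proof}[Proof of Theorem \ref{sharp}]
Constants implied by $\ll$ and $\asymp$ are independent of $n$. From \eqref{parameters},
\[
L_n\asymp(10^3\Gamma)^n,\qquad r_n\asymp(10^9\Gamma^2)^n .
\]
Since $p<p_*$, we have $\beta>0$, and at least one of Cases 1 and 3 below applies. Cases 2 and 3 give integer sizes.

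\emph{Case 1: $p<3\beta/2$.} Take $s_n=2^{-n}$. Choose $a_n^\pm,b_n^\pm\in[1,2]$ and $y_n\in[R_n^{1/\beta},2R_n^{1/\beta}]$ so that the whole collection is linearly independent over $\mathbb Q$. The size of a probe then determines its generation and how many particles of each species it has absorbed. These determine its state, so (C) holds.

Probes only grow, so $K(x,y)\le\max\{x,y\}^\beta$. Thus $K$ is of type $(0,\beta)$, and hence of type $(\alpha,\beta)$. Signals and markers contribute a finite amount to $M_p(\mu_0)$. For the probes,
\[
\rho_ny_n^p\asymp\Gamma^{-n}R_n^{p/\beta-1}\asymp\Big(\Gamma^{-1}\big(2\cdot10^9\,\Gamma^2\big)^{p/\beta-1}\Big)^n .
\]
This is summable for large $\Gamma$, because $2(p/\beta-1)<1$.

\emph{Integer sizes.} Let $W_n>2L_n$ be a multiple of $10$, and take
\[
a_n^\pm=10^{n+2}(W_n\pm1),\qquad b_n^+=10^n(W_n+2),\qquad b_n^-=10^n(W_n+3),
\]
with $y_n\equiv4\cdot10^n\pmod{10^{n+1}}$. Give an integer the label $(i,e)$ if its last nonzero decimal digit is $e$ and stands in the place of $10^i$. The numbers $a_n^+$, $a_n^-$, $b_n^+$, $b_n^-$ have labels $(n+2,1)$, $(n+2,9)$, $(n,2)$, $(n,3)$.

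Every signal absorbed by a probe of generation $n$ is a multiple of $10^{n+1}$. So the probe has label $(n,4)$ before it becomes active, $(n,6)$ in $\oplus$, and $(n,7)$ in $\ominus$. If it has size $y$ and score $j$, then
\[
(y-y_n)/10^{n+2}\equiv j\pmod{W_n},
\]
which determines $j$ since $|j|<W_n/2$. Thus (C) holds.

\emph{Case 2: $(p+2)(p-\beta)<\beta$.} Take $W_n=10L_n$. Signals and markers then have sizes $\asymp(10^4\Gamma)^n$. With $s_n=2^{-n}(10^4\Gamma)^{-np}$, their contribution to $M_p(\mu_0)$ is finite.

Let $y_n$ be the least integer in the required residue class with $y_n\ge R_n^{1/\beta}$. Since $R_n\ge10^{n+1}$, we have $y_n\asymp R_n^{1/\beta}$. Again $K(x,y)\le\max\{x,y\}^\beta$, and now
\[
\rho_ny_n^p\asymp\Big(\Gamma^{-1}\big(2\cdot10^{9+4p}\,\Gamma^{2+p}\big)^{p/\beta-1}\Big)^n .
\]
This is summable for large $\Gamma$, because $(2+p)(p/\beta-1)<1$.

\emph{Case 3: $p<\alpha+\beta$.} Take $\Gamma=2$ and $W_n=10Y^n$, where the integer $Y$ is large enough that $W_n>2L_n$ for all $n$. Let $y_n=10^n(W_n+4)$ and $s_n=2^{-n}(10Y)^{-np}$. All initial sizes in generation $n$ are $\asymp(10Y)^n$, and $\rho_n\le s_n$. Hence $M_p(\mu_0)<\infty$.

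In a merger with rate constant $R_n$, both sizes are $\gg(10Y)^n$. For large $Y$,
\[
R_n\asymp\big(8\cdot10^9(10Y)^p\big)^n\ll(10Y)^{n(\alpha+\beta)},
\]
so $K$ is of type $(\alpha,\beta)$.

In each case Proposition \ref{two} supplies the two solutions.
\end{proof}

\section{Examples}\label{examples}

\begin{example}[The class of Ball and Carr]
Take $\alpha=0$ and $\beta=1$. For each $p$ with
\[
1\le p<\tfrac12\big(\sqrt{13}-1\big)=1.302\ldots,
\]
Case 2 gives a kernel $K(i,j)\le\max\{i,j\}$ and data with $\sum k^pc_k(0)<\infty$ for which \eqref{discrete} has two global solutions. Both conserve mass, by Lemma \ref{moments}(c). So the hypotheses of the existence theorem of \cite{BC} do not imply uniqueness. By Corollary \ref{global}, the condition $\sum k^{3/2}c_k(0)<\infty$ does.
\end{example}

In the next two examples, $e(x,y)\in[0,1]$ is an arbitrary symmetric Borel function. It represents the probability that a collision results in a merger.

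\begin{example}[Free molecular coagulation]
For sizes $x,y\ge1$ let
\[
K(x,y)=e(x,y)\,\big(x^{1/3}+y^{1/3}\big)^2\big(x^{-1}+y^{-1}\big)^{1/2}.
\]
This kernel is of type $(0,2/3)$, the borderline case of Corollary \ref{global}. Every initial measure on $[1,\infty)$ of finite mass has a unique global solution. Norris's theorem asks for a moment of order $4/3$.
\end{example}

\begin{example}[Shear flow]
The kernel $e(x,y)\,(x^{1/3}+y^{1/3})^3$ is of type $(0,1)$. If $M_{3/2}(\mu_0)<\infty$, there is a unique global solution, and Theorem \ref{unique}(a) controls its dependence on $\mu_0$.
\end{example}

\section{Closing Remarks}\label{closing}

Theorems \ref{unique} and \ref{sharp} determine the critical moment for every type $(\alpha,\beta)$ in the class of measure-valued solutions. They also show that the smaller moment in \cite{FL} cannot be reached by growth conditions alone.

For integer sizes the threshold is exact when $\alpha\ge\beta/2$, but we have not determined it when $\alpha<\beta/2$. For type $(0,1)$ it lies between $(\sqrt{13}-1)/2$ and $3/2$. For type $(0,\beta)$ and data of finite mass, uniqueness holds for \eqref{discrete} if $\beta\le2/3$ and can fail if $\beta>3/4$. The loss arises because an integer probe needs large signal particles in order to record its score.

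Our counterexamples have atomic data and kernels that vanish on many pairs. We do not address whether these features can be removed. Theorem \ref{unique} has no such restrictions.

\appendix
\section{Appendix: Moment Bounds}

The following estimates are standard. We include the proof because we need them for every solution in the sense of Definition \ref{solution}.

\begin{lemma}\label{moments}
Let $\mu$ be a solution for a kernel of type $(\alpha,\beta)$.
\begin{itemize}
\item[(a)] If $0\le p\le1$, then $M_p(\mu_t)$ is nonincreasing.
\item[(b)] If $1<p\le2$, $p\ge\alpha+\beta$ and $M_p(\mu_s)\le M$, then $M_p(\mu_t)\le2M$ for $0\le t-s\le1/(8\kappa M)$.
\item[(c)] If $\alpha+\beta\le1$ and $M_1(\mu_0)<\infty$, then $\int x\,\mu_t(dx)$ is constant, and for $1<p\le2$,
\[
M_p(\mu_t)\le M_p(\mu_0)\exp\big(4\kappa M_1(\mu_0)\,t\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Use $f=\phi^p\mathbf 1_{(0,k]}$ in \eqref{weak}, and write $m_p(t)=\int f\,d\mu_t$. This is a finite continuous function of $t$. For $p\le1$ the function $f$ is subadditive, and letting $k\to\infty$ gives (a).

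Let $1<p\le2$ and $x\le y$. The quantity $f(x+y)-f(x)-f(y)$ is nonpositive if $x+y>k$, and is otherwise at most $4\phi(x)\phi(y)^{p-1}$. Moreover,
\[
K(x,y)\,\phi(x)\phi(y)^{p-1}\le\kappa\,\phi(x)^{1+\alpha}\phi(y)^{\beta-1}\phi(y)^p\le\kappa\,\phi(x)^{\alpha+\beta}\phi(y)^p .
\]
Hence
\[
m_p(t)\le m_p(s)+4\kappa\int_s^tm_{\alpha+\beta}(r)\,m_p(r)\,dr .
\]
In (b) we have $m_{\alpha+\beta}\le m_p$, and we compare with the equation $\dot m=4\kappa m^2$. In (c) we have $m_{\alpha+\beta}\le M_1(\mu_0)$, and we use Gronwall's lemma. Letting $k\to\infty$ gives both moment bounds.

Under the hypotheses of (c), $\iint K\,d\mu_t\,d\mu_t$ is bounded, so \eqref{weak} holds for $f(x)=\min\{x,k\}$. For this $f$,
\[
|f(x+y)-f(x)-f(y)|\,K(x,y)\le\min\{x,y\}\,K(x,y)\le\kappa\,\phi(x)\phi(y),
\]
and the left side tends to zero pointwise as $k\to\infty$. Dominated convergence gives conservation of mass.
\end{proof}

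\begin{thebibliography}{99}

\bibitem{Aldous} D.~J. Aldous, Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists, \emph{Bernoulli} 5 (1999), 3--48.

\bibitem{BLL} J. Banasiak, W. Lamb and Ph. Lauren\c cot, \emph{Analytic Methods for Coagulation-Fragmentation Models}, Vols.~I--II, CRC Press, 2019.

\bibitem{BC} J.~M. Ball and J. Carr, The discrete coagulation-fragmentation equations: existence, uniqueness, and density conservation, \emph{J. Stat. Phys.} 61 (1990), 203--234.

\bibitem{Norris} J.~R. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, \emph{Ann. Appl. Probab.} 9 (1999), 78--109.

\bibitem{FL} N. Fournier and Ph. Lauren\c cot, Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels, \emph{J. Funct. Anal.} 233 (2006), 351--379.

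\bibitem{DPTW} R. Dascaliuc, T.~N. Pham, E. Thomann and E.~C. Waymire, Doubly stochastic Yule cascades (Part I): The explosion problem in the time-reversible case, arXiv:2103.06912.

\bibitem{DFT} M. Deaconu, N. Fournier and E. Tanr\'e, A pure jump Markov process associated with Smoluchowski's coagulation equation, \emph{Ann. Probab.} 30 (2002), 1763--1796.

\bibitem{JS} J. Jacod and A.~N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{Wald} A. Wald, Sequential tests of statistical hypotheses, \emph{Ann. Math. Statist.} 16 (1945), 117--186.

\end{thebibliography}

\end{document}
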